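\documentclass[11pt,a4paper,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmno}{Theorem}
\newtheorem*{corno}{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\oH}{\operatorname{H}}
\newcommand{\NS}{\operatorname{NS}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\spe}{\operatorname{sp}}
\newcommand{\tD}{\widetilde{D}}
\newcommand{\tZ}{\widetilde{Z}}
\newcommand{\tP}{\widetilde{P}}

\title[Minimal genus on surfaces in $\PP^3$]{On the minimal genus function of smooth surfaces in projective space}
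\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, on a smooth surface of any degree $d\geq5$ in $\PP^3$, the adjunction inequality gives the minimal genus of every non-zero class of square zero, and of every class of non-negative square that is primitive modulo the hyperplane class. When $d\geq10$ is even, the same holds for every non-zero class of non-negative square satisfying the Hodge index inequality. As a corollary, we determine the classes represented by tori with trivial normal bundle.
\end{abstract}

\maketitle
\tableofcontents

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section*{Introduction}
Every two-dimensional homology class $A$ of a closed oriented smooth $4$-manifold is represented by a smoothly embedded, connected and oriented surface. The smallest genus of such a surface is denoted by $g(A)$, and the \emph{minimal genus problem} asks to compute the function $g$. We refer to \cite{Lawson} and \cite{DorfmeisterLi} for its history.

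The $4$-manifolds studied here are the smooth complex surfaces $X\subset\PP^3$ of degree $d\geq5$. They are simply connected and of general type, and their canonical class is $K_X=(d-4)h$, where $h$ is the hyperplane class. For a non-zero class $A$ with $A^2\geq0$, gauge theory gives the \emph{adjunction inequality}
\begin{equation}\label{eqn:adjunction}
2g(A)-2\geq A^2+(d-4)\,|A\cdot h|
\end{equation}
(\cite{KronheimerMrowka}, \cite{MorganSzaboTaubes}; see \cite[Section~2.4]{GompfStipsicz}). What is missing is a supply of surfaces that attain this bound. Smooth connected complex curves do, but on a very general $X$ their classes are multiples of $h$. Specialising the complex structure is not enough either: no curve has $A\cdot h=0$, and the only curves with $A\cdot h=1$ are lines.

For classes of non-negative square the problem has been solved on the projective plane by Kronheimer and Mrowka \cite{KronheimerMrowka}, on the quadric by Ruberman \cite{Ruberman}, and on $K3$ surfaces (see \cite{Lawson}). Rational and ruled surfaces were studied by B.-H.~Li and T.-J.~Li \cite{LiLi}. The closest result to ours is due to Hamilton \cite{Hamilton}, who showed that the adjunction bound is attained by a large set of classes on elliptic surfaces. Partial computations on some exotic manifolds are in \cite{StipsiczSzabo}. For $d\geq5$ we do not know of a published determination of $g$, even on the classes of square zero.

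We say that $A$ is \emph{primitive modulo $h$} if its image in the free group $\oH^2(X,\ZZ)/\ZZ h$ is primitive, and we put
$$\Delta(A)=(A\cdot h)^2-d\,A^2 .$$
The Hodge index inequality is the condition $\Delta(A)\geq0$.

\begin{thmno}[Theorem~\ref{thm:main}]
Let $X\subset\PP^3$ be a smooth surface of degree $d\geq5$, and let $A\in\oH^2(X,\ZZ)$ be a non-zero class with $A^2\geq0$. Then
$$g(A)=1+\frac{A^2+(d-4)\,|A\cdot h|}{2}$$
in each of the following cases:
\begin{enumerate}
\item $A$ is primitive modulo $h$;
\item $\Delta(A)$ is the square of an integer, which holds in particular if $A^2=0$;
\item $d\geq10$ is even and $\Delta(A)\geq0$.
\end{enumerate}
\end{thmno}

Since $b_2(X)\geq53$, the classes that are primitive modulo $h$ have density $1/\zeta(b_2(X)-1)>1-2^{-51}$. The other two items have no hypothesis on divisibility. The second one solves the minimal genus problem for classes of square zero in every degree, and it has the following consequence.

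\begin{corno}
A non-zero class $A\in\oH^2(X,\ZZ)$ is represented by an embedded torus with trivial normal bundle if and only if $A^2=A\cdot K_X=0$.
\end{corno}

We do not settle the problem for all classes of non-negative square. The cases that are left are listed in Remark~\ref{rmk:left}.

The proof goes as follows. By a theorem of Beauville and Ebeling, Eichler transvections of the primitive cohomology of $X$ are induced by diffeomorphisms. Hence $g(A)$ depends only on the primitive lattice of rank two containing $h$ and $A$, together with these two vectors, and it is enough to construct one surface for each such datum. Reductions of this kind, by means of a large group of diffeomorphisms, are also the basis of \cite{LiLi} and \cite{Hamilton}. For item (1) the surfaces are built in Section~\ref{section:pencil} from plane curves, a sphere and copies of a torus; the last two play the role of the nuclei in \cite{Hamilton}.

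If $A$ is not primitive modulo $h$, then it satisfies a congruence $A\equiv ah$ modulo some $m>1$, and this is a condition on the intersection of the surface with every cycle of $X$. To meet it, in Section~\ref{section:projections} we degenerate $X$ to a general projection of a different surface $Y$ of degree $d$. This degeneration was used by Moishezon \cite{Moishezon} to study the topology of $Y$; we use it to study $X$. We show that a curve on $Y$ can be isotoped so that it survives the smoothing as a surface satisfying the adjunction formula. The class of this surface is determined only up to rim tori, as happens for symplectic sums (\cite{IonelParker}), and the main point is that every choice is realised. In Section~\ref{section:main} we conclude by taking for $Y$ a quadric, the symmetric square of an elliptic curve, or an abelian surface.

\subsection*{Notations}
Throughout the paper $d\geq5$, and $X$ is a smooth surface of degree $d$ in $\PP^3$. On a closed oriented $4$-manifold we identify $\oH_2$ and $\oH^2$ by Poincar\'e duality, and we use the same symbol for an embedded oriented surface, or for a line bundle, and for its class. The hyperplane class of any subset of $\PP^3$ is denoted by $h$.

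A lattice is a finitely generated free abelian group with an integral symmetric bilinear form, possibly degenerate. If $\Lambda$ is non-degenerate, $\Lambda^*$ denotes its dual. The hyperbolic plane is denoted by $U$. A homomorphism of lattices is called \emph{isometric} if it preserves the forms; it need not be injective.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Preliminaries}\label{section:preliminaries}
\subsection{Sharp surfaces}
\begin{defn}
Let $Y$ be a compact complex surface. A closed, oriented and smoothly embedded real surface $\Sigma\subset Y$, possibly disconnected, is \emph{sharp} if
$$-\chi(\Sigma)=\Sigma^2+K_Y\cdot\Sigma.$$
A class is \emph{sharp} if it is represented by a connected sharp surface.
\end{defn}
If $A\in\oH^2(X,\ZZ)$ is a non-zero sharp class with $A^2\geq0$ and $A\cdot h\geq0$, then equality holds in (\ref{eqn:adjunction}).

\begin{example}\label{example:sharp}
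Smooth complex curves are sharp. So is an oriented surface $\Sigma$ that is totally real, that is, none of whose tangent planes is a complex line. In fact its normal bundle is $T\Sigma$ with the opposite orientation, so $\Sigma^2=-\chi(\Sigma)$, and $TY|_\Sigma=T\Sigma\otimes\CC$, so $K_Y\cdot\Sigma=0$.
\end{example}

\begin{rmk}\label{rmk:resolution}
Suppose that sharp surfaces $\Sigma_1,\dots,\Sigma_r$ meet transversally and positively, and that no three of them have a common point. Replacing a neighbourhood of each double point by an annulus gives an embedded surface of class $\sum\Sigma_i$ and Euler characteristic $\sum\chi(\Sigma_i)-2\sum_{i<j}\Sigma_i\cdot\Sigma_j$. This surface is therefore sharp. We call it the \emph{resolution} of $\bigcup\Sigma_i$.
\end{rmk}

\subsection{The monodromy group}
Any two smooth surfaces of degree $d$ are related by an orientation preserving diffeomorphism that respects $h$. Such a diffeomorphism respects the canonical class, so it sends sharp classes to sharp classes. The class $h$ is primitive, because some smooth surface of degree $d$ contains a line.

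\begin{thm}[\protect{\cite[Th\'eor\`eme~2]{Beauville}, \cite{Ebeling}}]\label{thm:monodromy}
Every isometry of $\oH^2(X,\ZZ)$ that fixes $h$ and has trivial real spinor norm is a monodromy operator of the family of smooth surfaces of degree $d$. In particular, it is induced by an orientation preserving diffeomorphism.
\end{thm}

\begin{prop}\label{prop:transitive}
Let $B,B'\in\oH^2(X,\ZZ)$ be primitive modulo $h$, with $B\cdot h=B'\cdot h$ and $B^2=B'^2$. Then there is an orientation preserving diffeomorphism of $X$ that fixes $h$ and sends $B$ to $B'$.
\end{prop}
\begin{proof}
The lattice $\Lambda=h^\perp$ is even, because $K_X$ is characteristic. Since $\oH^2(X,\ZZ)$ is unimodular, the orthogonal projection identifies $\oH^2(X,\ZZ)/\ZZ h$ with $\Lambda^*$, and the product with $h$ identifies $\Lambda^*/\Lambda$ with $\ZZ/d\ZZ$. Both indices of inertia of $\Lambda$ are at least $8$, so $\Lambda$ contains $U^2$ as a direct summand by \cite[Corollary~1.13.5]{Nikulin}.

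The projections $\beta$ and $\beta'$ of $B$ and $B'$ are primitive vectors of $\Lambda^*$ with the same square and the same class in $\Lambda^*/\Lambda$. The Eichler criterion (\cite[Proposition~3.3~(i)]{GritsenkoHulekSankaran}) says that, in an even lattice containing $U^2$, two such vectors are related by a product $\tau$ of Eichler transvections. Transvections act trivially on $\Lambda^*/\Lambda$, and they have trivial real spinor norm because they are unipotent. Hence $\tau$ extends to an isometry of $\oH^2(X,\ZZ)$ to which Theorem~\ref{thm:monodromy} applies. It sends $B=\beta+\frac{B\cdot h}{d}h$ to $B'$.
\end{proof}

\subsection{General projections}\label{subsection:projections}
Let $Y$ be a smooth connected projective surface and $L$ a very ample line bundle with $L^2=d$, embedding $Y$ in $\PP^r$. Put
$$\nu(Y,L)=6L^2+4L\cdot K_Y+K_Y^2-c_2(Y).$$
This number vanishes when $r=3$. We assume that it is positive, so that $r\geq4$. The next statement collects the general projection theorem, the classical double point formulas and Franchetta's irreducibility theorem. The only exception to the latter is the Veronese surface, which has degree $4$.

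\begin{thm}[\protect{\cite{MezzettiPortelli}, \cite{Moishezon}, \cite[Section~4.6]{GriffithsHarris}}]\label{thm:projection}
A general linear projection $f\colon Y\to\PP^3$ is the normalisation of a surface $X_0$ of degree $d$ with the following properties.
\begin{enumerate}
\item At a singular point, $X_0$ has local equation $xy=0$, or $xyz=0$ (a triple point), or $x^2=y^2z$ (a pinch point).
\item There are $\nu(Y,L)$ pinch points.
\item The singular locus $D$ of $X_0$ is an irreducible curve, and $\tD=f^{-1}(D)$ has class $(d-4)L-K_Y$.
\end{enumerate}
\end{thm}

The double cover $\tD\to D$ is ramified over the pinch points, so $\tD$ is irreducible too. Its singularities are three nodes over each triple point.

\begin{rmk}\label{rmk:avoid}
We can choose $f$ so that $\tD$ avoids a given finite subset of $Y$. In fact the secant and tangent lines through a point of $Y$ sweep out a variety of dimension at most $3$, while the centre of the projection has codimension $4$.
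\end{rmk}

Let $F$ be the equation of $X_0$ and $G$ a general form of degree $d$. Fix an open neighbourhood $V\subset\PP^3$ of $X_0$ that deformation retracts onto $X_0$. For small $t\neq0$, the surface $X_t=\{F=tG\}$ is smooth and contained in $V$. Restriction gives the specialisation map
$$\spe\colon\oH^2(X_0,\ZZ)=\oH^2(V,\ZZ)\longrightarrow\oH^2(X_t,\ZZ).$$
It sends $h$ to $h$. Since $[X_t]=f_*[Y]$ in $\oH_4(V,\ZZ)$, we have
\begin{equation}\label{eqn:products}
\spe(\xi)\cdot\spe(\eta)=f^*\xi\cdot f^*\eta .
\end{equation}

\begin{thm}[\protect{\cite[Theorem~1.2]{MaximPaunescuTibar}}]\label{thm:vanishing}
Let $\cX$ be the total space of the family $\{X_t\}$ over a small disc. Then $\oH^2(\cX,X_t;\ZZ)=0$ and $\oH^3(\cX,X_t;\ZZ)$ is free. Consequently $\spe$ is injective and has torsion free cokernel.
\end{thm}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Sharp classes coming from a pencil of plane curves}\label{section:pencil}
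The goal of this section is the following result.
\begin{thm}\label{thm:primitive}
Let $A\in\oH^2(X,\ZZ)$ be primitive modulo $h$, with $A^2\geq0$ and $A\cdot h\geq0$. Then $A$ is sharp.
\end{thm}

We first describe a convenient model of $X$. Let $\ell_1,\dots,\ell_{d-1}$ be affine linear functions on $\CC^2$ defining lines of which no two are parallel and no three are concurrent, and put $q=\ell_1\cdots\ell_{d-1}$. The closures of the fibres of $q$ are transverse to the line at infinity. Hence $q$ is a smooth fibre bundle outside its finite set $\Omega$ of critical values. Put
$$p(s)=\lambda s\left((1-s)^{d-1}-4^{1-d}\right),\qquad\Theta=\{s\in\CC\mid |s-1|=1/2\}.$$
The roots of $p$ are simple, $d-1$ of them lie inside the circle $\Theta$, and $p/\lambda$ is positive between the two roots $0$ and $3/4$. We take $\lambda\in\CC$ general and of large modulus, so that:
\begin{itemize}
\item $\Omega$ contains no critical value of $p$ and is disjoint from the ray $\lambda\RR_{>0}$;
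\item there is $\rho>0$ such that $|p|>\rho$ on $\Theta$ and $\Omega\subset\{|c|<\rho\}$.
\end{itemize}

The affine surface $W^0=\{q(u,w)=p(s)\}\subset\CC^3$ is then smooth. If $x_0$ is the homogenising coordinate, its closure in $\PP^3$ has an equation $x_0y=s^d$, where the form $y$ has $d-1$ simple zeros on the line $x_0=s=0$. So the closure has $d-1$ singular points, all of type $A_{d-1}$. Let $W$ be its minimal resolution. By simultaneous resolution of rational double points (\cite{Brieskorn}), there is an orientation preserving diffeomorphism $W\cong X$ that respects $h$ and the canonical class.

The ideal $(x_0,s)$ becomes invertible on the minimal resolution of $x_0y=s^d$. Therefore the function $s$ on $W^0$ extends to a morphism $\pi\colon W\to\PP^1$, whose general fibre $\Phi$ is a smooth plane curve of degree $d-1$. We denote by $M_i$ and $M_i'$ the closures in $W$ of the lines $\{\ell_i=0,\ s=0\}$ and $\{\ell_i=0,\ s=3/4\}$. They have square $2-d$ by the adjunction formula. Notice that the curve $\{q=0\}$ stays connected when one of its nodes is removed, so the vanishing cycle of each node is non-separating in the nearby fibres.

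\begin{lemma}\label{lemma:nucleus}
There are an oriented totally real sphere $\sigma\subset W^0$ lying over $[0,3/4]$, and an oriented totally real torus $T\subset W^0$ lying over $\Theta$, with the following properties. The sphere meets each of $T$, $M_1$ and $M_2'$ transversally and positively in one point, and it is disjoint from $M_i$ for $i\geq3$.
\end{lemma}
\begin{proof}
Near the node $\ell_1=\ell_2=0$, choose coordinates $a$ and $b$ that are multiples of $\ell_1$ and $\ell_2$ by units and satisfy $q=\lambda ab$. For small $c\in\lambda\RR_{\geq0}$ put $\delta_c=\{b=\bar a,\ |a|^2=c/\lambda\}\subset q^{-1}(c)$, and continue this family of circles along the whole ray by trivialising $q$. Define
$$\sigma=\bigcup_{s\in[0,3/4]}\delta_{p(s)}\times\{s\}.$$
Near either end, $(a,b)$ are coordinates on $W^0$ and $\sigma=\{b=\bar a\}$. Elsewhere the tangent plane of $\sigma$ meets the tangent line of the fibre of $\pi$ in a real line. So $\sigma$ is a totally real sphere. It meets each of $M_1$, $M_2$, $M_1'$, $M_2'$ transversally in one point, and it misses the other lines over the roots of $p$. The divisors of the functions $s$ and $\ell_2$ on $W^0$ have intersection number zero with $\sigma$, which gives
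$$\sigma\cdot M_1=-\sigma\cdot M_2=\sigma\cdot M_2'.$$
We orient $\sigma$ so that this number is $1$.

Let $\hat q$ be the homogenisation of $q$. Multiplication by $\tau$ identifies $q^{-1}(\tau^{1-d})$ with the affine curve $\{\hat q(u,w,\tau)=1\}$. These curves are smooth and transverse to the line at infinity for $|\tau|^{d-1}<1/\rho$, including $\tau=0$, so they form a trivial bundle over this disc. Since $p$ has winding number $d-1$ along $\Theta$, we can write $p|_\Theta=\tau^{1-d}$ for a smooth map $\tau$ from $\Theta$ to the disc. Hence $W^0$ is a trivial bundle over $\Theta$.

The circle $\Theta$ crosses $[0,3/4]$ only at $s=1/2$. In the affine fibre over this point choose a simple closed curve $\gamma$ meeting the non-separating curve $\delta_{p(1/2)}$ transversally in one point. The torus $T=\gamma\times\Theta$ is totally real for the same reason as $\sigma$, and it meets $\sigma$ transversally in one point. We orient it so that $T\cdot\sigma=1$.
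\end{proof}

By Example~\ref{example:sharp}, $\sigma$ and $T$ are sharp, with $\sigma^2=-2$, $T^2=0$ and $h\cdot\sigma=h\cdot T=0$.

\begin{proof}[Proof of Theorem~\ref{thm:primitive}]
Put $k=A\cdot h$. If $k=0$, put $j=0$ and $C=\emptyset$. Otherwise write $k=j(d-1)+r$ with $j\geq0$ and $1\leq r\leq d-1$, and define a union $C$ of $r$ lines by
$$C=\begin{cases}M_1\cup M_3\cup\dots\cup M_{r+1}&\text{if }r\leq d-2,\\ M_1\cup M_3\cup\dots\cup M_{d-1}\cup M_2'&\text{if }r=d-1.\end{cases}$$
For $i\geq0$ consider the class
$$A_i=C+j\Phi+\sigma+iT.$$
We have $A_i\cdot h=k$. Since $A_i\cdot T=1$ and $h\cdot T=0$, the class $A_i$ is primitive modulo $h$. Moreover $A_i^2=A_0^2+2i$, where $A_0^2$ equals $-2$, $-r(d-1-r)$ or $6-2d$ in the three cases. So $A_0^2$ is negative. Both $A^2$ and $A_0^2$ are congruent to $(d-4)k$ modulo $2$, hence $A_i^2=A^2$ for some $i\geq 0$. By Proposition~\ref{prop:transitive} it is enough to show that $A_i$ is sharp.

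Suppose first that $j=0$. The union of $C$, $\sigma$ and $i$ parallel copies of $T$ is connected, so its resolution $\Sigma'$ is a connected sharp surface by Remark~\ref{rmk:resolution}, and we are done.

If $j>0$, choose a small annulus $S^1\times[0,1]\subset M_1$ encircling the node $M_1\cap M_3$. It extends to an embedded product $S^1\times[0,1]\times D^2$, disjoint from $\sigma$, $T$ and the other lines, on which $\pi$ is the projection to a small disc $D^2$ around $0$. Take the fibres over $j$ general points $s_1,\dots,s_j\in D^2\setminus[0,3/4]$. If the resolution is performed close enough to the double points, these fibres are disjoint from $\Sigma'$. Together with $\Sigma'$ they form a sharp surface of class $A_i$, which meets the product in $S^1\times[0,1]\times\{0,s_1,\dots,s_j\}$.

Replace these annuli by $S^1\times\beta$, where $\beta\subset[0,1]\times D^2$ is a braid that permutes the $j+1$ points cyclically. This changes neither the Euler characteristic nor the homology class. The annulus in each smooth fibre is a neighbourhood of a vanishing cycle, so its complement is connected. Therefore the new surface is connected.
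\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Sharp classes coming from general projections}\label{section:projections}
In this section we transport curves from an auxiliary surface $Y$ to $X$. By a \emph{simple normal crossing curve} we mean a non-empty union of distinct smooth curves that meet transversally, no three of them through a point.

\begin{thm}\label{thm:transfer}
Let $Y$ be a smooth connected projective surface such that $\oH^2(Y,\ZZ)$ is torsion free, and let $L$ be a very ample line bundle with $L^2=d$ and $\nu(Y,L)\geq b_1(Y)+4$. Let $N\subset\oH^2(X,\ZZ)$ be a primitive sublattice of rank two containing $h$, and let
$$\iota\colon N\longrightarrow\oH^2(Y,\ZZ)$$
be an isometric homomorphism with $\iota(h)=L$. Then a class $A\in N$ is sharp in each of the following cases:
\begin{enumerate}
\item $\iota(A)=0$;
\item $\iota(A)$ is the class of a simple normal crossing curve $C$, and $(d-4)L-K_Y$ has degree at least $2$ on each connected component of $C$.
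\end{enumerate}
\end{thm}

We stress that $\iota$ is not required to be injective, nor to have primitive image. For the rest of the section we use the notation of Section~\ref{subsection:projections}. In case (2) we choose $f$, by Remark~\ref{rmk:avoid}, so that $\tD$ contains neither a node nor a component of $C$.

\subsection{The cohomology of the singular surface}
\begin{lemma}\label{lemma:lift}
Let $b\in\oH^2(Y,\ZZ)$ be such that $b\cdot\tD$ is even. Then there exists $\eta\in\oH^2(X_0,\ZZ)$ such that $f^*\eta=b$ and $\spe(\eta)$ is primitive modulo $h$.
\end{lemma}
\begin{proof}
The space $X_0$ is obtained by gluing $Y$ to $D$ along the map $\tD\to D$. Thus there is an exact sequence, with integral coefficients,
$$\oH^1(Y)\oplus\oH^1(D)\to\oH^1(\tD)\to\oH^2(X_0)\to\oH^2(Y)\oplus\oH^2(D)\to\oH^2(\tD).$$
Both curves are irreducible, so $\oH^2(D)\to\oH^2(\tD)$ is multiplication by $2$ on $\ZZ$. It follows that $b=f^*\eta_0$ for some $\eta_0$, and that $R=\ker f^*$ is the cokernel of the first map.

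Let $\gamma$ be the geometric genus of $D$, let $\tau$ be the number of triple points, and put $\nu=\nu(Y,L)$. Then $b_1(D)=2\gamma+2\tau$, while the Riemann--Hurwitz formula gives $b_1(\tD)=4\gamma-2+\nu+3\tau$. Hence
$$\operatorname{rk}R\geq 2\gamma+\tau+\nu-2-b_1(Y)\geq2.$$

Put $\Lambda_0=\oH^2(X_0,\ZZ)$. By Theorem~\ref{thm:vanishing}, $\Lambda_0/\ZZ h$ is a direct summand of the free group $\oH^2(X_t,\ZZ)/\ZZ h$. The group $R$ injects into $\Lambda_0/\ZZ h$, and the cokernel is the quotient of the free group $\Lambda_0/R\subset\oH^2(Y,\ZZ)$ by one element. The torsion of this cokernel is therefore cyclic, so at most one elementary divisor of $R\subset\Lambda_0/\ZZ h$ is different from $1$. As $R$ has rank at least $2$, there are $\rho\in R$ and a homomorphism $\theta\colon\Lambda_0\to\ZZ$ with $\theta(h)=0$ and $\theta(\rho)=1$.

The class $\eta=\eta_0+(1-\theta(\eta_0))\rho$ satisfies $f^*\eta=b$ and $\theta(\eta)=1$. So it is primitive in $\Lambda_0/\ZZ h$, and hence in $\oH^2(X_t,\ZZ)/\ZZ h$.
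\end{proof}

\subsection{Adapted sections}
Let $Z\subset D$ be the finite set consisting of the triple points, the pinch points and the zeros of $G$, and put $\tZ=f^{-1}(Z)$. Then $\tD\setminus\tZ$ is a smooth connected curve. A class $\gamma\in\oH_1(\tD\setminus\tZ,\ZZ)$ defines a class $\gamma^\vee\in\oH^1(\tD,\ZZ)$, whose value on a loop $\delta$ is the intersection number $\gamma\cdot\delta$. The map $\gamma\mapsto\gamma^\vee$ is the composition
\begin{equation}\label{eqn:duality}
\oH_1(\tD\setminus\tZ,\ZZ)\cong\oH^1(\tD,\tZ;\ZZ)\longrightarrow\oH^1(\tD,\ZZ),
\end{equation}
and it is surjective because $\tZ$ is finite.

Fix a class $\xi\in\oH^2(X_0,\ZZ)$ whose degree $n$ on $D$ is non-negative. Notice that $f^*\xi\cdot\tD=2n$. Let $\cE$ be the smooth complex line bundle on $V$ with $c_1(\cE)=\xi$. Choose a set $P=\{p_1,\dots,p_n\}\subset D\setminus Z$ of $n$ points, and put $\tP=f^{-1}(P)$. Around each $p_i$ choose holomorphic coordinates $(x,y,z)$, centred at $p_i$, such that
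$$F/G=xy.$$
Since $D$ is irreducible, $\cE|_D$ is topologically isomorphic to $\cO_D(P)$. So we can fix a smooth section $e$ of $\cE$, defined on a neighbourhood of $D$ in $V$, which has no zeros on $D\setminus P$ and equals $z$ in a trivialisation around each $p_i$.

\begin{defn}
A smooth section $s$ of $f^*\cE$ is \emph{adapted} if it is transverse to the zero section and, on a neighbourhood of $\tD$, we have $s=u\,f^*e$ for a smooth function $u$ with values in $\CC^*$. The \emph{defect} of $s$ is the homotopy class $[u]\in\oH^1(\tD,\ZZ)$. We denote by $C_s\subset Y$ the oriented zero locus of $s$.
\end{defn}

\begin{lemma}\label{lemma:descent}
Suppose that there is an adapted section $s$ with zero defect, such that $C_s$ is sharp in $Y$ and $f(C_s)$ is connected. Then $\spe(\xi)$ is sharp in $X_t$ for small $t\neq0$.
\end{lemma}
\begin{proof}
The function $u$ has a smooth logarithm near $\tD$. Cutting it off, we obtain a nowhere vanishing function on $Y$ that agrees with $u$ near $\tD$. After dividing $s$ by it, we can assume that $s=f^*e$ near $\tD$. The map $f$ embeds $Y\setminus\tD$ as a closed submanifold of $V\setminus D$. A partition of unity then gives a smooth section $\hat s$ of $\cE$ on $V$ such that $\hat s=e$ near $D$ and $f^*\hat s=s$.

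Let $\Sigma$ be the zero locus of $\hat s$ on $X_t$. In a small ball around $p_i$ it is the annulus $\{xy=t,\ z=0\}$, and it is cut out transversally there. The section $\hat s$ has no zeros near the rest of $D$. Outside a neighbourhood of $D$, the surfaces $X_t$ converge smoothly to $X_0$, on which $\hat s$ is transverse to zero. Therefore, for small $t$, $\Sigma$ is a smooth surface of class $\spe(\xi)$. It is obtained from $C_s$ by removing a disc around each point of $\tP$ and joining the two boundary circles over each $p_i$ by an annulus. In particular $\Sigma$ is connected, and
$$-\chi(\Sigma)=-\chi(C_s)+2n=C_s^2+(K_Y+\tD)\cdot C_s=C_s^2+(d-4)L\cdot C_s.$$
By (\ref{eqn:products}), this is $\Sigma^2+K_{X_t}\cdot\Sigma$.
\end{proof}

\subsection{Removing the defect}
\begin{prop}\label{prop:torus}
If $f^*\xi=0$, then there is an adapted section with zero defect whose zero locus is a sharp torus.
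\end{prop}
\begin{proof}
Here $n=0$ and $f^*\cE$ is trivial. We fix a trivialisation and regard sections as functions, so that $f^*e$ has a class $[f^*e]\in\oH^1(\tD,\ZZ)$. By (\ref{eqn:duality}) this class is $\gamma^\vee$ for some $\gamma$.

Let $M$ be the compact connected surface obtained from $\tD$ by removing a small open neighbourhood of $\tZ$. Let $\mathcal N\subset Y$ be a closed normal disc bundle over $M$ that meets $\tD$ only along $M$. The bundle projection and the radius define a map $\varpi\colon\mathcal N\to M\times[0,1]$, which is an oriented circle bundle over $M\times(0,1]$. Represent $\gamma$ by an oriented knot $\kappa$ in the interior of the $3$-manifold $M\times[0,1]$.

The knot is the transverse zero locus of a section of a complex line bundle on $M\times[0,1]$. This section trivialises the bundle near
$$M'=(M\times\{1\})\cup(\partial M\times[0,1]),$$
and the trivialisation extends because $M'$ is a deformation retract of $M\times[0,1]$. So $\kappa$ is the transverse zero locus of a function $\psi\colon M\times[0,1]\to\CC$ that equals $1$ near $M'$. We can assume that $\psi$ is independent of the second variable near $M\times\{0\}$.

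Let $s$ be the function $\psi\circ\varpi$, extended by $1$ to the whole of $Y$. It is adapted, and its zero locus is the torus $\varpi^{-1}(\kappa)$. This torus is null-homologous in $Y$, hence sharp. The winding number of $s$ along a loop $\delta\subset\tD$ is the algebraic number of zeros of $\psi$ on $(\delta\cap M)\times[0,1]$, which is $\gamma\cdot\delta$ up to a universal sign. After replacing $\psi$ by $\bar\psi$ if necessary, we get $[s|_{\tD}]=\gamma^\vee=[f^*e]$, and the defect vanishes.
\end{proof}

\begin{prop}\label{prop:curve}
Suppose that $f^*\xi$ is the class of the curve $C$ in item (2) of Theorem~\ref{thm:transfer}. Then there is an adapted section $s$ with zero defect, such that $C_s$ is sharp and $f(C_s)$ is connected.
\end{prop}
\begin{proof}
We first construct an adapted section, ignoring its defect.

Resolve the nodes of $C$, away from $\tD$. Around a point of $C\cap\tD$, choose holomorphic coordinates $(v,w)$ with $C=\{w=0\}$, and replace $C$ by the graph $w=\epsilon\phi(v)$, where $\phi$ is a cut-off function of small support that equals $1$ near $0$. For $\epsilon\in\CC$ small and general, the graph meets $\tD$ only where it is holomorphic, transversally and outside $\tZ$. We obtain a sharp surface $C'$ that meets $\tD$ transversally and positively in $2n$ points of $\tD\setminus\tZ$. By hypothesis, each of its connected components $C_1',\dots,C_l'$ contains at least two of these points.

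We can therefore choose a bijection $C'\cap\tD\to\tP$ that, for every $i<l$, sends a point of $C_i'$ and a point of $C'_{i+1}$ to the two preimages of $p_i$. Since $\tD\setminus\tZ$ is connected, this bijection is realised by an isotopy of $Y$ that preserves $\tD$ and is the identity near $\tZ$. A further such isotopy, supported near $\tP$, straightens the surface so that it coincides with $\{z\circ f=0\}$ near $\tP$. The orientations agree because all the intersections are positive. Call $C''$ the resulting surface. It is sharp, and $f(C'')$ is connected.

Choose a tubular neighbourhood of $C''$ whose fibre coordinate near $\tP$ is $z\circ f$. It defines a complex line bundle on $Y$, with a section that vanishes transversally along $C''$ and equals $z\circ f$ near $\tP$. This bundle has first Chern class $f^*\xi$, so it is isomorphic to $f^*\cE$. We obtain an adapted section $s_0$ with zero locus $C''$.

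Now we change the defect. Fix $\tilde p\in\tP$. Let $\gamma\colon[0,1]\to\tD\setminus\tZ$ be a smooth loop based at $\tilde p$ that avoids the other points of $\tP$. There is an isotopy $\varphi_\tau$ of $Y$, with $\varphi_0=\operatorname{id}$, such that:
\begin{itemize}
\item $\varphi_\tau$ preserves $\tD$ and is the identity near $\tZ$ and near $\tP\setminus\{\tilde p\}$;
\item $\varphi_\tau(\tilde p)=\gamma(\tau)$, and $\varphi_1$ is the identity near $\tilde p$.
\end{itemize}
The last condition can be achieved by a local correction, because the linear automorphisms of $T_{\tilde p}Y$ that preserve $T_{\tilde p}\tD$ and both orientations form a connected group.

Lift $\varphi_\tau$ to $f^*\cE$ by parallel transport for a connection, and let $s_\tau$ be the image of $s_0$. Then $s_1$ is adapted, with zero locus $\varphi_1(C'')$. This surface is sharp, and its image under $f$ is connected because $\varphi_1$ fixes $\tP$ pointwise.

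Let $\delta$ be a loop in $\tD\setminus\tP$ transverse to $\gamma$; such loops generate $\oH_1(\tD,\ZZ)$. The winding numbers of $s_1/f^*e$ and $s_0/f^*e$ along $\delta$ differ by the algebraic number of zeros of $s_\tau/f^*e$ on $\delta\times[0,1]$. These zeros occur exactly when $\gamma(\tau)$ crosses $\delta$, so their number is $\gamma\cdot\delta$ up to a universal sign. Thus the defects of $s_1$ and $s_0$ differ by $\pm\gamma^\vee$. Since (\ref{eqn:duality}) is surjective, we can choose $\gamma$ so that $s_1$ has zero defect.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:transfer}}
Complete $h$ to a basis $(h,B)$ of $N$, and write $A=ah+mB$. Since $N$ is primitive, $B$ is primitive modulo $h$. Put $b=\iota(B)$. The canonical classes of $X$ and $Y$ are characteristic, so
$$b\cdot\tD=K_X\cdot B-K_Y\cdot b\equiv B^2-b^2=0\pmod 2.$$
Let $\eta$ be the lift of $b$ given by Lemma~\ref{lemma:lift}, and put $B'=\spe(\eta)$. Then $B'$ is primitive modulo $h$, and (\ref{eqn:products}) gives $B'\cdot h=B\cdot h$ and $B'^2=B^2$.

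The class $\xi=ah+m\eta$ satisfies $f^*\xi=\iota(A)$. By Proposition~\ref{prop:torus} in case (1), and by Proposition~\ref{prop:curve} in case (2), Lemma~\ref{lemma:descent} applies to $\xi$. Hence $ah+mB'$ is sharp in $X_t$. By Proposition~\ref{prop:transitive} there is an orientation preserving diffeomorphism $X_t\cong X$ that respects $h$ and sends $B'$ to $B$. It sends $ah+mB'$ to $A$, which is therefore sharp.\qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The minimal genus function}\label{section:main}
We apply Theorem~\ref{thm:transfer} to three kinds of surfaces. To check very ampleness we use the following consequence of Reider's theorem \cite{Reider}: if $L-K_Y$ is nef, $(L-K_Y)^2\geq10$ and $L$ is not very ample, then there is an effective divisor $\Gamma\neq0$ with $\Gamma^2\leq0$ and $(L-K_Y)\cdot\Gamma\leq2$.

\begin{example}[The quadric]\label{example:quadric}
Let $Y=\PP^1\times\PP^1$, with rulings $\Phi$ and $\Phi'$. Every non-zero class $x\Phi+y\Phi'$ with $x,y\geq0$ is represented by a simple normal crossing union of rulings. If $L=x\Phi+y\Phi'$ with $x,y>0$ and $2xy=d$, then $L$ is very ample and
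$$\nu(Y,L)=6d-8(x+y)+4\geq2d-4\geq b_1(Y)+4.$$
\end{example}

\begin{example}[The symmetric square of an elliptic curve]\label{example:symmetric}
Let $E$ be an elliptic curve and $Y=\Sym^2E$. The sum map makes $Y$ a $\PP^1$-bundle over $E$. The group $\oH^2(Y,\ZZ)$ is freely generated by the fibre $\Phi$ and by the class $S$ of the sections $S_p=\{\{p,p'\}\mid p'\in E\}$. We have $S^2=S\cdot\Phi=1$ and $-K_Y=2S-\Phi$. The coordinates $(x,y)=(b\cdot\Phi,-b\cdot K_Y)$ of a class $b$ give an identification
$$\oH^2(Y,\ZZ)=\{(x,y)\in\ZZ^2\mid x\equiv y \bmod 2\},\qquad (x,y)\cdot(x',y')=\frac{xy'+x'y}{2},$$
under which $S=(1,1)$, $\Phi=(0,2)$ and $-K_Y=(2,0)$.

There is a second fibration $Y\to E/\{\pm1\}$, given by $\{p,p'\}\mapsto\pm(p-p')$. Its general fibre has class $(4,0)$, and the reduced fibre over a non-zero $2$-torsion point is a smooth curve of class $(2,0)$. In particular $\Phi$ and $-K_Y$ are nef, so effective classes have $x,y\geq0$. Conversely, every non-zero class with $x,y\geq0$ is represented by a simple normal crossing curve. It is enough to take $\min(x,y)$ general sections $S_p$, together with general fibres of one of the two fibrations and at most one curve of class $(2,0)$.

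Let $L=(x,y)$ with $0<x\leq y$ and $xy=d$, so that $y\geq3$. The class $L-K_Y=(x+2,y)$ is nef and has square $d+2y\geq11$. An effective divisor $\Gamma\neq0$ with $\Gamma^2\leq0$ has class $(2j,0)$ or $(0,2j)$ with $j\geq1$, and then $(L-K_Y)\cdot\Gamma$ equals $jy$ or $j(x+2)$. Both numbers are at least $3$, so $L$ is very ample. Finally,
$$\nu(Y,L)=6d-4y\geq2d\geq b_1(Y)+4.$$
\end{example}

\begin{example}[Abelian surfaces]\label{example:abelian}
Let $N$ be an even lattice of signature $(1,1)$ without non-zero isotropic vectors. It embeds primitively in $U^3$. In fact, if its Gram matrix is $\left(\begin{smallmatrix}2a&b\\ b&2c\end{smallmatrix}\right)$ and $(e_i,f_i)$ are the standard bases of the copies of $U$, we can use the vectors $e_1+af_1$ and $e_2+cf_2+bf_1$. By the surjectivity of the period map for two-dimensional complex tori (\cite{Shioda}), a very general period in $N^\perp\otimes\CC$ gives an abelian surface $Y$ with $\NS(Y)\cong N$.

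Every curve on $Y$ has positive square. Every class in the positive cone of $\NS(Y)$ is ample and, since $Y$ contains no elliptic curves, it is represented by a smooth curve (\cite[Sections~10.1 and~11.8]{BirkenhakeLange}). If $L$ is such a class and $L^2=d\geq10$, then $L$ is very ample by Reider's theorem, and $\nu(Y,L)=6d\geq b_1(Y)+4$.
\end{example}

\begin{rmk}\label{rmk:degree two}
In the three examples $\oH^2(Y,\ZZ)$ is torsion free, and $(d-4)L-K_Y$ has degree at least $2$ on every irreducible curve $C$. Since $-K_Y$ is nef, this is clear if $L\cdot C\geq2$. If $L\cdot C=1$, then $C$ is a line with $C^2\geq0$, so $-K_Y\cdot C\geq2$.
\end{rmk}

\begin{lemma}\label{lemma:isotropic}
Let $N$ be a lattice of rank two that contains a non-zero isotropic vector, and let $h\in N$ have square $d$. Then there are a pair $(Y,L)$ as in Example~\ref{example:quadric} or Example~\ref{example:symmetric}, and an isometric homomorphism $\iota\colon N\to\oH^2(Y,\ZZ)$ with $\iota(h)=L$.
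\end{lemma}
\begin{proof}
Choose a basis $(u,v)$ of $N$ with $u^2=0$. If $v^2$ is even, take $Y=\PP^1\times\PP^1$ and put
$$\iota(u)=(u\cdot v)\Phi,\qquad\iota(v)=\Phi'+\frac{v^2}{2}\Phi.$$
If $v^2$ is odd, take $Y=\Sym^2E$ and put
$$\iota(u)=(u\cdot v)\Phi,\qquad\iota(v)=S+\frac{v^2-1}{2}\Phi.$$
In both cases $\iota$ is isometric, so $\iota(h)$ has square $d>0$. After replacing $\iota$ by $-\iota$ if necessary, both coordinates $x$ and $y$ of $\iota(h)$ are positive. In the second case we can also compose with the isometry $(x,y)\mapsto(y,x)$, and so assume that $x\leq y$.
\end{proof}

\begin{thm}\label{thm:main}
Let $A\in\oH^2(X,\ZZ)$ be a non-zero class with $A^2\geq0$. Then equality holds in (\ref{eqn:adjunction}) in each of the following cases:
\begin{enumerate}
\item $A$ is primitive modulo $h$;
\item $\Delta(A)$ is the square of an integer;
\item $d\geq10$ is even and $\Delta(A)\geq0$.
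\end{enumerate}
\end{thm}
\begin{proof}
Since $g(A)=g(-A)$, we can assume that $A\cdot h\geq0$, and we have to show that $A$ is sharp. In case (1) this is Theorem~\ref{thm:primitive}.

Positive multiples of $h$ are represented by smooth connected curves. So we can assume that $h$ and $A$ are linearly independent. Let $N\subset\oH^2(X,\ZZ)$ be the primitive sublattice of rank two that contains them. The Gram determinant of $h$ and $A$ is $-\Delta(A)$, hence $N$ contains a non-zero isotropic vector if and only if $\Delta(A)$ is a square.

In case (2), let $(Y,L)$ and $\iota$ be given by Lemma~\ref{lemma:isotropic}. In case (3) we can then assume that $\Delta(A)$ is positive and not a square. The lattice $N$ has signature $(1,1)$, and it is even because $K_X=(d-4)h$ is divisible by $2$. Let $Y$ be the abelian surface of Example~\ref{example:abelian}, and choose the sign of the isometry $\iota\colon N\to\NS(Y)$ so that $L=\iota(h)$ is ample.

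In both cases $\iota(A)$ belongs to $\NS(Y)$, which has signature $(1,1)$, and it satisfies $\iota(A)^2\geq0$ and $\iota(A)\cdot L\geq0$. Thus $\iota(A)$ lies in the closure of the positive cone. By the three examples, it is either zero or the class of a simple normal crossing curve. The other hypotheses of Theorem~\ref{thm:transfer} were checked in the examples and in Remark~\ref{rmk:degree two}. Therefore $A$ is sharp.
\end{proof}

If $A^2=0$, then $\Delta(A)=(A\cdot h)^2$ and item (2) applies. An oriented surface has trivial normal bundle exactly when its class has square zero, so the corollary in the introduction follows.

\begin{rmk}
The following two classes illustrate item (2).

Let $d$ be even, and take $Y=\PP^1\times\PP^1$ with $L=\frac d2\Phi+\Phi'$. Lemma~\ref{lemma:lift}, applied to $\Phi$, gives a class $A$ with $A\cdot h=1$ and $A^2=0$. Its minimal genus is $(d-2)/2$. It is not the class of a curve on any smooth surface of degree $d$, because lines have square $2-d$.

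Let $d=9$, and take $Y=\Sym^2E$ with $L=3S$. Lemma~\ref{lemma:lift}, applied to $S$, gives a class $B$ that is primitive modulo $h$, with $B\cdot h=3$ and $B^2=1$. The class $A=3B-h$ is primitive and is represented by a torus. Its product with every class of $h^\perp$ is divisible by $3$, so no monodromy operator sends it to the class of the torus $T$ of Lemma~\ref{lemma:nucleus}.
\end{rmk}

\begin{rmk}\label{rmk:left}
The non-zero classes of non-negative square that are not covered by Theorem~\ref{thm:main} have $A^2>0$, are not primitive modulo $h$, and are of two kinds. Either $\Delta(A)<0$; or $\Delta(A)$ is positive and not a square, and $d$ is odd or equal to $6$ or $8$. For the first kind, the Hodge index theorem shows that no surface $Y$ satisfies the hypotheses of Theorem~\ref{thm:transfer}. We make no claim about these classes.
\end{rmk}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
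\end{document}
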